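# Paley graphs beyond the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Paley graph of order $q$ contains every graph on at most $(1-\varepsilon)\log_2q$ vertices as an induced subgraph, with asymptotically the same frequency as a random graph. We also show that $(2-\varepsilon)\log_2q$ random vertices induce an almost uniformly distributed graph. The constants 1 and 2 are best possible, the first because of square $q$. Finally, we prove the conjecture of McDonald, Sahay and Wyman that the squares in $\mathbb F_q$ have VC-dimension $(1+o(1))\log_2q$.

## 1. Introduction

Let $q$ be an odd prime power and $\chi$ the quadratic character of $\mathbb F_q$. For distinct $x_1,\dots,x_k\in\mathbb F_q$, let $G(x)$ be the graph on $[k]$ in which $i<j$ are adjacent when $\chi(x_i-x_j)=1$. If $q\equiv1\pmod4$, this is a labelled induced subgraph of the Paley graph $\mathcal P_q$. Otherwise it encodes a subtournament of the Paley tournament. Let $\nu_k$ be the law of $G(x)$ for a uniformly random tuple of distinct elements.

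For how large a $k$ does $\nu_k$ resemble the uniform distribution? See [10] for a discussion of this question.

### Previous results

* **Universality.** Bollobás and Thomason [2] deduced from Weil's bound that $\mathcal P_q$ contains every graph on $(\frac12-o(1))\log_2q$ vertices as an induced subgraph. Graham and Spencer [8] used the same method for tournaments.
* **Counting.** The counting theorems of Thomason [14] and of Basak, Bhamidi, Chakraborty and Nobel [1] give the expected number of copies in the same range. Under degree and codegree hypotheses alone, the constant $\frac12$ is optimal [1].
* **Cliques.** The best lower bound valid for all $q\equiv1\pmod 4$ is due to Kim, Yip and Yoo [9]: $\omega(\mathcal P_q)\ge(1-o(1))\log_{2.936}q\approx0.644\log_2q$. Larger cliques are known for square $q$ and, by Graham and Ringrose, for infinitely many primes (see [9]).
* **VC-dimension.** Let $\mathcal S_q$ be the set of nonzero squares. A set $Y$ is *shattered* if each of its subsets has the form $Y\cap(\mathcal S_q+x)$, and $\operatorname{VCdim}(\mathcal S_q)$ is the largest size of a shattered set. McDonald, Sahay and Wyman [12] proved the lower bound $(\frac12-o(1))\log_2q$ and conjectured the value $(1+o(1))\log_2q$; see also [3]. Rodgers and Sahay [13] proved the analogue for random sets.

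### New results

**Theorem 1.** Fix $0<\varepsilon<1$ and let $q\to\infty$ through odd prime powers.

**(a)** If $k\le(1-\varepsilon)\log_2q$, then every graph $G$ on $[k]$ satisfies
$$\nu_k(G)=\big(1+O_\varepsilon(q^{-\varepsilon/24})\big)2^{-\binom k2}.$$

**(b)** If $k\le(2-\varepsilon)\log_2q$, then $\nu_k$ is within total variation distance $O_\varepsilon(q^{-\varepsilon/48})$ of the uniform distribution.

Thus $\mathcal P_q$ contains all graphs on $(1-o(1))\log_2q$ vertices and almost all graphs on $(2-o(1))\log_2q$ vertices. In particular,
$$\omega(\mathcal P_q)\ge(1-o(1))\log_2q .$$

Part (b) is sharp for every sequence of $q$: at $k=\lceil(2+\varepsilon)\log_2q\rceil$ there are only $o(2^{\binom k2})$ tuples. Part (a) is sharp for square $q$. The subfield of order $\sqrt q$ is then a clique, so at $k=\lceil(1+\varepsilon)\log_2q\rceil$ the complete graph has probability at least $(1-o(1))q^{-k/2}$, far above $2^{-\binom k2}$. We do not determine whether the range in (a) can be extended for prime $q$.

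**Theorem 2.** For all sufficiently large odd prime powers $q$,
$$\log_2q-\log_2\log_2q-401\le\operatorname{VCdim}(\mathcal S_q)\le\log_2q .$$

### Method

Our argument has a loose parallel in the scheme of [1]. There one adds vertices one at a time, shows that each "bad" step is exponentially rare, and reorders the vertices so that these rarities multiply. That paper also observes that higher codegrees give higher moments, which can move the $\frac12$ barrier. Its theorem to that effect needs codegree errors below $\sqrt q$ by a power of $q$, so it gives no improvement for Paley graphs.

For Theorem 1 we work on the Fourier side. The Fourier coefficients of $\nu_k$ are character sums indexed by graphs $H$. A step is bad if summing over one variable produces no cancellation. We bound the number of graphs $H$ with many bad steps (Sections 2 and 3), and then sum the Fourier series (Section 4). For Theorem 2 we use higher moments directly; that proof, in Section 5, is independent of the rest.

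We use **Weil's bound** in the following form. If $f\in\mathbb F_q[x]$ has $r$ distinct roots in $\overline{\mathbb F}_q$ and is not a constant times a square, then $|\sum_x\chi(f(x))|\le(r-1)\sqrt q$.

## 2. The defect of a graph

Let $H$ be a graph on a set $V$ of $v$ vertices, and let $P,Z\subseteq V$ be disjoint. Pin the vertices of $Z$ at distinct points of the plane. Let $\mathcal C(P|Z)$ be the space of injective maps from $P$ to the complement of these points.

Let $L_H$ be the following rank-one $\mathbb Q$-local system on $\mathcal C(P|Z)$. Its monodromy along a loop is $(-1)^n$, where $n$ is the sum of the winding numbers of $x_a-x_b$ over the edges $ab$ of $H[P\cup Z]$. Define the **defect**
$$d(P|Z)=\max\{j:\ H_c^{|P|+j}(\mathcal C(P|Z),L_H)\ne0\},$$
with value $-\infty$ if all these groups vanish. Put $d(H)=d(V|\varnothing)$.

The defect does not depend on where $Z$ is pinned. It depends only on those edges within $P\cup Z$ that meet $P$. Also $d(\varnothing|Z)=0$.

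We use three standard tools for compactly supported cohomology: the Künneth formula, the long exact sequence of a closed subset, and the Leray spectral sequence. The last applies to the maps that forget points, which are fibre bundles.

**Lemma 3.** Let $B,W\subseteq V$ be disjoint, let $W'\subseteq W$, and put $N=2^{|W'|}$. Regard each $E\subseteq B\times W'$ as a graph. For every finite-rank local system $\mathcal F$ on $\mathcal C(B|W)$, compactly supported cohomology vanishes below degree $|B|$, and
$$\sum_E\sum_{j\ge0}N^j\dim H_c^{|B|+j}(\mathcal C(B|W),\mathcal F\otimes L_E)\le(vN)^{|B|}\operatorname{rk}\mathcal F .$$

*Proof.* We induct on $|B|$, the empty case being trivial. Let $\pi$ forget a vertex $y\in B$. Write $E=E_y\sqcup E'$, where $E_y$ consists of the edges at $y$, so that $L_E=L_{E_y}\otimes\pi^*L_{E'}$. Put $\mathcal G^i_{E_y}=R^i\pi_!(\mathcal F\otimes L_{E_y})$.

The fibre is a plane with at most $v-1$ punctures. By Poincaré duality, $\mathcal G^0_{E_y}=0$ and $\operatorname{rk}\mathcal G^1_{E_y}\le(v-1)\operatorname{rk}\mathcal F$.

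The stalk of $\mathcal G^2_{E_y}$ is dual to the subspace of the stalk of $\mathcal F^\vee$ on which the fundamental group of the fibre acts by the character of $L_{E_y}$. Different sets $E_y$ give different characters, so these subspaces are independent. Hence $\sum_{E_y}\operatorname{rk}\mathcal G^2_{E_y}\le\operatorname{rk}\mathcal F$.

By Leray and induction, the vanishing statement holds, and the required sum is at most
$$(vN)^{|B|-1}\sum_{E_y}\big(\operatorname{rk}\mathcal G^1_{E_y}+N\operatorname{rk}\mathcal G^2_{E_y}\big)\le(vN)^{|B|}\operatorname{rk}\mathcal F.\qquad\square$$

The terms $\mathcal G^2$ are the bad steps. Taking $W'=\varnothing$ shows that $d(P|Z)\in\{-\infty,0,1,\dots,|P|\}$ and
$$\dim H_c^*(\mathcal C(P|Z),L_H)\le v^{|P|}.\tag{1}$$

**Lemma 4.** The defect has the following properties.

**(a) Pinning.** If $Y\subseteq P$, then $d(P|Z)\le d(P\setminus Y\,|\,Z\cup Y)+|Y|$.

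**(b) Removing pins.** If $Z'\subseteq Z$, then $d(P|Z)\le d(Q|Z')$ for some $Q\subseteq P$.

**(c) Cutting.** If $Z=Z_1\sqcup Z_2$ and $s$ is an integer with $1\le s\le|P|$, then there is a partition $P=A\sqcup M\sqcup Q$ with $|A|<s\le|A|+|M|$ and
$$d(P|Z)\le d(A|Z_1)+d(Q|Z_2)+1.$$

**(d) Rarity.** Let $C,B,W$ be disjoint and $W'\subseteq W$. Fix $H$ outside $B\times W'$, and suppose $d(C|B\cup W)$ is finite. For each integer $h$, at most $v^v2^{(|B|-h)|W'|}$ choices of $H$ on $B\times W'$ satisfy
$$d(C\cup B\,|\,W)\ge d(C\,|\,B\cup W)+h.$$

*Proof.* (a) Apply Leray to $\mathcal C(P|Z)\to\mathcal C(Y|Z)$. The base has real dimension $2|Y|$.

(b) Draw disjoint rays from the points of $Z\setminus Z'$ to infinity, avoiding $Z'$. Their complement is homeomorphic to a plane. Stratify $\mathcal C(P|Z)$ by the set $Q$ of vertices lying off the rays.

Each stratum is a disjoint union of copies of $\mathcal C(Q|Z')\times\mathbb R^{|P\setminus Q|}$. The local system on it comes from the first factor, since no vertex of $Q$ winds around a point on a ray. A nonzero cohomology group of the whole space forces one in the same degree on some stratum.

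(c) We use the following model of the plane. Start with the strip $(0,1)\times\mathbb R$. For each $z\in Z_1$, choose a bounded open interval on its left side; for each $z\in Z_2$, choose one on its right side. Take these intervals to have disjoint closures. Add each interval to the strip, glue it to itself by reflection in its midpoint, and pin $z$ at that midpoint.

The resulting surface is homeomorphic to the plane, and the folded intervals are rays from the pins to infinity. The first coordinate gives a continuous function $f$ from this surface to $[0,1]$.

Given a configuration, let $c$ be the $s$th smallest of the values $f(x_a)$, $a\in P$. Let $A,M,Q$ be the sets of vertices with $f<c$, $f=c$ and $f>c$, respectively. Then $|A|<s\le|A|+|M|$. Stratify by $(A,M,Q)$ and by whether $c=0$, $0<c<1$ or $c=1$. These strata are the pieces of a finite filtration by closed sets, because $c$ is continuous and $|M|$ is upper semicontinuous.

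If $0<c<1$, rescale the first coordinate to move $c$ to $\frac12$. This identifies the stratum with a disjoint union of copies of
$$\mathcal C(A|Z_1)\times\mathcal C(Q|Z_2)\times\mathbb R^{|M|+1}.$$
If $c=0$ then $A=\varnothing$, and if $c=1$ then $Q=\varnothing$. In these cases the same description holds with $\mathbb R^{|M|}$ as the last factor.

The two sides of the cut are disjoint simply connected regions, so the local system on each stratum is the exterior product of those on the factors. The Künneth formula and the long exact sequences give (c).

(d) Let $H_0$ be the choice with no edges in $B\times W'$. Let $\pi:\mathcal C(C\cup B|W)\to\mathcal C(B|W)$ be the projection, and put $\mathcal F=\bigoplus_iR^i\pi_!L_{H_0}$. By (1), $\operatorname{rk}\mathcal F\le v^{|C|}$.

If $H=H_0\cup E$ satisfies the stated inequality, then Leray gives $H_c^{|B|+j}(\mathcal F\otimes L_E)\ne0$ for some $j\ge h$. Now apply Lemma 3. $\square$

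## 3. Few graphs have large defect

**Theorem 5.** For every $\eta>0$, all sufficiently large $v$, and all $0\le w\le v$, at most $2^{vw/2+\eta v^2}$ graphs $H$ on $[v]$ have $d(H)\ge v-w$.

A bad step saves one bit for each vertex that is still pinned. In a fixed vertex order, all the bad steps might come last, when they save little. This gives only the exponent $vw-w^2/2$, and leads back to the $\frac12$ barrier. We use cutting to find orders in which the bad steps are spread out, and so obtain a short description of $H$.

### 3.1. Passing to a limit

Suppose Theorem 5 fails for some $\eta$ along a sequence $v_n\to\infty$. Measure description length by Kolmogorov complexity, relative to an oracle for the function $(H,P,Z)\mapsto d(P|Z)$. By counting programs, there are graphs $H_n$ on $[v_n]$ with $d(H_n)\ge0$ and complexity at least
$$\tfrac12v_n\big(v_n-d(H_n)\big)+\eta v_n^2-1.\tag{2}$$

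Fix a nonprincipal ultrafilter, and take all limits in $n$ along it. Let $V$ now be the ultraproduct of the sets $[v_n]$, with its Loeb probability measure (see [5]). An *internal set* $A$ is given by a sequence $A_n\subseteq[v_n]$. Every measurable set differs from an internal set by a null set.

**For the rest of this section, all vertex sets are internal, and sizes and defects are normalized:**
$$|A|=\lim|A_n|/v_n,\qquad d(P|Z)=\lim d(P_n|Z_n)/v_n .$$
Parts (a)–(c) of Lemma 4 pass to the limit. In (c), the term $+1$ disappears and the strict inequality becomes weak.

Write $[A,B]$ for the set of unordered pairs with one end in $A$ and the other in $B$. Put $[A]=[A,A]$ and $T(A)=[A,V]$. A *pair set* $F$ is a finite Boolean combination of such sets, and $|F|=\lim|F_n|/v_n^2$. Thus $|[A]|=|A|^2/2$.

Let $K(F)$ be the limit of $v_n^{-2}$ times the complexity of $(F_n,H_n\cap F_n)$. Specifying finitely many vertex sets takes $O(v_n)$ bits, which is negligible. Hence $K$ is monotone and
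$$K(F'\cup F)\le K(F')+|F|.$$
We say that revealing $F$ after $F'$ *costs* $K(F'\cup F)-K(F')$. Revealing $F$ *outright* means using the bound $|F|$. By (2),
$$K([V])\ge\tfrac12\big(1-d(V|\varnothing)\big)+\eta .\tag{3}$$

**Lemma 6.** Let $P,W$ be disjoint, with $d(P|W)$ finite. Let $B\subseteq P$, $W'\subseteq W$ and $a,b\ge0$. Suppose that
$$d(P|W)-d(P\setminus S\,|\,W\cup S)\ge a|S|-b\qquad\text{for all }S\subseteq B.$$
Suppose also that all pairs within $P\cup W$ that meet $P$ have been revealed, except for a pair set $F\subseteq[B,W']$. Then $F$ costs at most $(1-a)|F|+b|W'|$.

*Proof.* Partition $B$ into $B_1,\dots,B_r$ so that $F=\bigsqcup_j[B_j,W_j]$, with $|W_1|\le\dots\le|W_r|$. Put $S_j=B_j\cup\dots\cup B_r$, $S_{r+1}=\varnothing$ and $d_j=d(P\setminus S_j|W\cup S_j)$. Each $d_j$ is finite by Lemma 4(a).

Reveal the sets $[B_j,W_j]$ in increasing order of $j$. At step $j$, every other pair on which $d_j$ and $d_{j+1}$ depend is already known. By Lemma 4(d), we can specify the increase in defect and then the position of the true choice in the list of choices giving that increase. This costs at most $\big(|B_j|-(d_{j+1}-d_j)\big)|W_j|$.

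With $W_0=\varnothing$, summation by parts shows that the total saving is
$$\sum_j(d_{r+1}-d_j)(|W_j|-|W_{j-1}|)\ge\sum_j(a|S_j|-b)(|W_j|-|W_{j-1}|)=a|F|-b|W_r|.\qquad\square$$

### 3.2. Prices

For an interval $J\subseteq[0,1)$ of positive length and an integer $t\ge1$, let $Z_t(J)$ be the internal set given by
$$\{x\in[v_n]:\ (tx/v_n\bmod1)\in J\}.$$
It has measure $|J|$. As $t\to\infty$, its indicator converges weakly in $L^2(V)$ to the constant $|J|$. Indeed, the corresponding statement holds on $[0,1]$ by the Riemann–Lebesgue lemma, and $x\mapsto\lim x_n/v_n$ is measure preserving. Below, $o(1)$ refers to $t\to\infty$.

A *price* is a measurable function $p:V\to[0,1]$, and we write $p(A)=\int_Ap$. Define
$$e_t(p,J,R)=\sup\{d(P|Z_t(J))-p(P):\ P\subseteq R\setminus Z_t(J)\}\ge0 .$$
By Lemma 4(b), this does not decrease when $J$ shrinks.

Call $p$ **feasible** if $e_t(p,J,V)\to0$ for every $J$. The constant price 1 is feasible, and an $L^1$-limit of feasible prices is feasible. Pinning $Z_t(J)$, and letting first $t\to\infty$ and then $|J|\to0$, shows that
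$$d(V|\varnothing)\le p(V)\qquad\text{for every feasible }p.\tag{4}$$

The next proposition is the main step. If a price cannot be lowered, then some pairs can be revealed at a discount nearly equal to that price.

**Proposition 7.** Let $V=D\sqcup U$ with $|U|>0$. Let $p$ be feasible, with $p\ge\rho>0$ everywhere and $p=\rho$ on $U$. Suppose that $p_\Delta=p-\Delta\mathbf 1_U$ is infeasible for every $0<\Delta<\rho$. Then for every $0<\gamma<1$ there is $X\subseteq U$ with $|X|>0$ and
$$K(T(D\cup X))\le K(T(D))+(1-\rho+\gamma)N_X,$$
where $N_X=|X|^2/2+|X||U\setminus X|$ is the size of $T(D\cup X)\setminus T(D)$.

*Proof.* Regard $T(D)$ as revealed throughout. Call $X\subseteq U$ **$\Delta$-active** if $\limsup_te_t(p_\Delta,J,D\cup X)>0$ for some $J$. By hypothesis, $U$ is $\Delta$-active for every $0<\Delta<\rho$.

Given a $\Delta$-active $X$, choose $J$ and $\kappa>0$ such that $e_t(p_\Delta,J,D\cup X)>\kappa$ for infinitely many $t$. Shrink $J$ so that $|J|\le\kappa$, and write $Z_t=Z_t(J)$. For these $t$, choose $P_t\subseteq(D\cup X)\setminus Z_t$ with
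$$d(P_t|Z_t)-p_\Delta(P_t)\ge\max\{\kappa,\ e_t(p_\Delta,J,D\cup X)-2^{-t}\}.\tag{5}$$
Pass to a subsequence along which $\mathbf 1_{P_t\cap U}$ converges weakly to some $\mu$, and put $m=\int\mu$. We call these data a *witness* for $X$. Feasibility of $p$ gives $\kappa\le\Delta m$. Hence
$$|X|\ge m>0,\qquad|J|\le\Delta m .$$

**Claim 1.** *Suppose $X'\subseteq X$, $\Delta\le\Delta'<\rho$, and $\int_{X\setminus X'}\mu\le(\Delta'-\Delta)m$. Then $X'$ is $\Delta'$-active.*

Put $S_t=P_t\cap(X\setminus X')$. By Lemma 4(a,b), there is $Q_t\subseteq P_t\setminus S_t$ with $d(Q_t|Z_t)\ge d(P_t|Z_t)-|S_t|$. Then $Q_t\subseteq D\cup X'$, and
$$d(Q_t|Z_t)-p_{\Delta'}(Q_t)\ge\kappa+(\Delta'-\Delta)|P_t\cap U|-|S_t|\ge\kappa-o(1).$$
This proves Claim 1.

**Claim 2 (crossing pairs).** *Every $\Delta$-active set $X_0$ contains a $\Delta$-active set $X$ with the following property. Once $[X]$ is revealed, $[X,U\setminus X]$ costs at most $(1-\rho+\Delta)|X||U\setminus X|$.*

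Take a witness for $X_0$, and let $X\subseteq X_0$ equal $\{\mu>0\}$ up to a null set. It is $\Delta$-active by Claim 1. The sets $S_t=P_t\cap(X_0\setminus X)$ have measure $o(1)$. Given $\xi>0$, pass to a subsequence with $\sum_t(|S_t|+2^{-t})<\xi$.

The indicators of $P_t\times Z_t$ converge weakly on $X\times(U\setminus X)$ to the positive function $(x,y)\mapsto\mu(x)|J|$. The set that none of these rectangles covers is therefore null. Choose finitely many $t$ whose rectangles cover all but measure $\xi$, and reveal the corresponding sets $T(S_t)$ outright.

For $S\subseteq P_t\cap X$, Lemma 4(b) and (5) give a set $Q\subseteq P_t\setminus S$ with
$$d(P_t\setminus S\,|\,Z_t\cup S)\le d(Q|Z_t)\le d(P_t|Z_t)-(\rho-\Delta)|S|+2^{-t}.$$
For each chosen $t$ in turn, apply Lemma 6 with $P=P_t$, $W=Z_t$, $a=\rho-\Delta$ and $b=2^{-t}$. Take $F$ to be the unrevealed part of $[P_t\cap X,\ Z_t\cap(U\setminus X)]$. The other pairs that the lemma requires lie in $T(D)\cup T(S_t)\cup[X]$.

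Finally, reveal the uncovered pairs outright. The total cost exceeds the claimed bound by at most $2\xi$. Since $\xi$ is arbitrary, Claim 2 follows.

**Claim 3 (pairs inside a witness).** *Fix a witness for a $\Delta$-active set. For all large $t$ and every pair set $F'\supseteq T(D)$, revealing $[P_t\cap U]$ after $F'$ costs at most*
$$(1-\rho)\,\big|[P_t\cap U]\setminus F'\big|+6\Delta m^2/\rho .$$

Put $\sigma=\Delta m$ and $r=\lceil1/\sigma\rceil$. Split $J$ into consecutive intervals $J_1,\dots,J_{r+1}$, and put $G_i=Z_t(J_{i+1}\cup\dots\cup J_{r+1})$. Thus $G_0=Z_t$.

Start with $Q_0=P_t$. While $|Q_{i-1}|>\sigma$, use Lemma 4(c) to write $Q_{i-1}=A_i\sqcup M_i\sqcup Q_i$ with $|A_i|\le\sigma\le|A_i|+|M_i|$ and
$$d(Q_{i-1}|G_{i-1})\le d(A_i|Z_t(J_i))+d(Q_i|G_i).$$
The process stops at some $\ell\le r$, with $|Q_\ell|\le\sigma$.

Put $\lambda_i=p(Q_i)-d(Q_i|G_i)$. By (5), $\lambda_0\le\sigma+o(1)$. Feasibility of $p$, applied to $Q_i$ and to $A_i$, gives
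$$-o(1)\le\lambda_i\le\lambda_{i-1}-p(M_i)+o(1).$$
Since $r$ does not depend on $t$, it follows that $\lambda_i\le\sigma+o(1)$ and $\rho|M_i|\le\sigma+o(1)$. Consequently every removed set $Y_i=A_i\cup M_i$ is small:
$$|Y_i|\le2\sigma/\rho+o(1).$$

Reveal $[P_t\cap U,Z_t]$, $[Q_\ell\cap U]$ and all the sets $[Y_i\cap U]$ outright. This costs at most $\sigma m+\sigma m/\rho+o(1)$.

Now reveal $[Q_i\cap U,Y_i\cap U]$ for $i=\ell,\ell-1,\dots,1$. Put $W=Y_i\cup G_{i-1}$. By Lemma 4(a),
$$d(Q_i|W)\ge p(Q_{i-1})-\lambda_{i-1}-|Y_i|\ge p(Q_i)-3\sigma/\rho-o(1).$$
By Lemma 4(b) and feasibility, uniformly for $S\subseteq Q_i$,
$$d(Q_i\setminus S\,|\,W\cup S)\le p(Q_i\setminus S)+o(1).$$
At step $i$, the pairs in $[Q_i]$, $[Q_i,G_{i-1}]$ and $T(D)$ are known. So Lemma 6 applies with $P=Q_i$, $W'=Y_i\cap U$, $a=\rho$ and $b=3\sigma/\rho+o(1)$.

The error terms from Lemma 6 sum to at most $3\sigma m/\rho+o(1)$. All the extra costs together are therefore at most $5\sigma m/\rho+o(1)$, which proves Claim 3.

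**Choice of $X$.** Let $s(\Delta)$ be the infimum of the measures of the $\Delta$-active sets. As $\Delta\downarrow0$, it increases to a limit $s^*$.

*Case $s^*=0$.* Take $\Delta<\min(\rho,\gamma/2)$, and take $X$ from Claim 2 with $|X|\le\gamma|U|/2$. Since $N_X\ge|X||U|/2$, revealing $[X]$ outright costs at most $\gamma N_X/2$. Claim 2 finishes this case.

*Case $s^*>0$.* Put $\beta=\gamma(s^*)^2/64$. Choose $0<\Delta'<\rho$ with $s(\Delta')\ge s^*-\beta$. Then choose
$$0<\Delta\le\min\{\Delta'/2,\ \gamma/2,\ \rho\beta^2\Delta'^2/12\}.$$
Take $X$ from Claim 2 with $|X|\le s^*+\beta$, and take a witness for $X$. Let $X'\subseteq X$ equal $\{\mu\ge\Delta'm/2\}$ up to a null set. By Claim 1, $X'$ is $\Delta'$-active. Hence $|X'|\ge s^*-\beta$ and $|X\setminus X'|\le2\beta$.

Suppose the unrevealed part $E$ of $[X']$ has size greater than $\beta$. By weak convergence, for large $t$,
$$\big|E\cap[P_t\cap U]\big|\ge\beta(\Delta'm/2)^2 .$$
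Reveal $[P_t\cap U]$ for such a $t$ using Claim 3, and repeat. There are at most $2/(\beta\Delta'^2m^2)$ rounds. Their error terms total at most $12\Delta/(\rho\beta\Delta'^2)\le\beta$.

The rest of $[X]$ has size at most $3\beta$, and we reveal it outright. So $[X]$ costs at most $(1-\rho)|X|^2/2+4\beta$. Since $N_X\ge(s^*)^2/8$, we have $4\beta\le\gamma N_X/2$. Claim 2 again finishes the proof. $\square$

### 3.3. Proof of Theorem 5

Fix $0<\gamma<\min(1,\eta)$. A *state* is a pair $(D,p)$, taken up to null sets, with three properties:

1. The price $p$ is feasible.
2. For some $\rho\ge0$, we have $p\ge\rho$ everywhere and $p=\rho$ off $D$.
3. We have
$$K(T(D))\le\frac12\iint_{x\in D\text{ or }y\in D}\big(1+\gamma-\max\{p(x),p(y)\}\big)\,dx\,dy .\tag{6}$$

The pair $(\varnothing,1)$ is a state. Put $(D,p)\preceq(D',p')$ when $D\subseteq D'$ and $p'\le p$.

The quantity $|D|-p(V)$ is strictly increasing in this order, so every chain has a cofinal increasing sequence. The limit of such a sequence is a state: feasibility is closed in $L^1$, and both sides of (6) are continuous in $(\mathbf 1_D,p)\in L^1\times L^1$. By Zorn's lemma there is a maximal state $(D,p)$.

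Suppose $|D|<1$. Each of the following cases produces a larger state.

* If $\rho=0$, reveal all remaining pairs outright. Then $(V,p)$ is a state.
* If $p_\Delta$ is feasible for some $0<\Delta<\rho$, then $(D,p_\Delta)$ is a state, because the right side of (6) is unchanged.
* Otherwise, Proposition 7 gives a state $(D\cup X,p)$.

Hence $|D|=1$. Now (6) and (4) give
$$K([V])\le\tfrac12\big(1+\gamma-p(V)\big)\le\tfrac12\big(1+\gamma-d(V|\varnothing)\big),$$
which contradicts (3). $\square$

## 4. Proof of Theorem 1

Sizes and defects now have their ordinary meanings again. For a graph $H$ on $[v]$, with $v\ge2$, put
$$f_H=\prod_{ij\in H,\ i<j}(x_i-x_j),\qquad\Sigma(H)=\sum_{x_1,\dots,x_v\in\mathbb F_q\text{ distinct}}\chi(f_H(x)).$$

**Lemma 8.** $|\Sigma(H)|\le v^vq^{(v+d(H))/2}$. In particular, $\Sigma(H)=0$ if $d(H)=-\infty$.

*Proof.* Let $\mathcal U$ be the scheme of $v$ distinct points on the affine line over $\mathbb Z[1/2]$. Let $\mathcal L$ be the rank-one $\ell$-adic sheaf attached to the étale double cover $y^2=f_H$, where $\ell$ is a prime not dividing $2q$. Over $\mathbb C$, it corresponds to $L_H$.

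The Grothendieck–Lefschetz formula gives
$$\Sigma(H)=\sum_i(-1)^i\operatorname{tr}\big(\mathrm{Frob}_q\mid H_c^i(\mathcal U_{\overline{\mathbb F}_q},\mathcal L)\big).$$
By Deligne [4, Théorème 3.3.1], the eigenvalues on $H^i_c$ have absolute value at most $q^{i/2}$.

We also use the standard comparison theorem for tame covers (see [7, §7]). For a finite étale cover of the complement of a relative normal crossings divisor in a smooth proper scheme over $\mathbb Z[1/2]$, the $\ell$-adic cohomology of the fibre over $\overline{\mathbb F}_q$ agrees with that of the complex fibre. This is compatible with deck transformations, and holds for compact supports by Poincaré duality.

Here $\mathcal U\cong M_{0,v+1}\times\mathbb A^1\times\mathbb G_m$ has such a compactification, namely $\overline M_{0,v+1}\times\mathbb P^1\times\mathbb P^1$. So the groups above vanish for $i>v+d(H)$, and by (1) their total dimension is at most $v^v$. $\square$

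When $d(H)$ is close to $v$, the error $\eta v^2$ in Theorem 5 matters. The following cruder bound handles that range.

**Lemma 9.** If $H$ has no isolated vertices, then $|\Sigma(H)|\le v^{3v}q^{v-v/12}$.

*Proof.* Take a maximal family of vertex-disjoint paths with two edges each, and let $c$ be its size.

*Suppose $c<v/6$.* The uncovered vertices induce a graph of maximum degree at most 1. So $H$ has an independent set $I$ of size $a\ge v/4$. Fix distinct values for the variables outside $I$.

Up to sign, the remaining sum is $\sum\prod_{i\in I}g_i(x_i)$ over distinct $x_i$. Here $g_i(x)=\chi(\prod_{j\sim i}(x-x_j))$, redefined to be zero at all the fixed values. Weil's bound gives $|\sum_xg_i(x)|\le2v\sqrt q$. By inclusion–exclusion, the remaining sum equals
$$\sum_{\pi\in\operatorname{Sym}(I)}\operatorname{sgn}(\pi)\prod_{\text{cycles }C\text{ of }\pi}\ \sum_x\prod_{i\in C}g_i(x).$$
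Each cycle of length at least 2 contributes at most $q$. So the absolute value is at most $a!\,(2v\sqrt q)^a$, and $|\Sigma(H)|\le v^{3v}q^{v-v/8}$.

*Suppose $c\ge v/6$.* Fix the variables outside the paths, and let $\Sigma'$ be the remaining sum. Apply Cauchy–Schwarz in the $2c$ variables at the endpoints of the paths:
$$|\Sigma'|^2\le q^{2c}\sum_{y,y'}\ \prod_{\text{endpoints }i}\ \Big|\sum_{x\notin y\cup y'}\chi\Big(\prod_{\text{centres }j\sim i}(x-y_j)(x-y_j')\Big)\Big| .$$
Here $y$ and $y'$ each range over tuples of distinct values for the $c$ centres.

Suppose exactly $u$ entries of $y'$ do not occur in $y$. There are at most $\binom cuq^{c+u}c^{c-u}$ such pairs. Each new entry $y_j'$ is a simple root of the polynomials at both endpoints of its path. So $2u$ of the inner sums are at most $4c\sqrt q$ in absolute value. Therefore
$$|\Sigma'|^2\le q^{4c}\sum_u\binom cuq^{c+u}c^{c-u}(16c^2/q)^u=q^{5c}(c+16c^2)^c .$$
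Thus $|\Sigma(H)|\le(5c)^cq^{v-c/2}$, which suffices. $\square$

Let $\tau(H)$ be the average of $\chi(f_H)$ over tuples of distinct elements. It is unchanged when isolated vertices are deleted. We claim that for $a\in\{1,2\}$ and $k\le(a-\varepsilon)\log_2q$,
$$\sum_{H\text{ on }[k],\ H\ne\varnothing}|\tau(H)|^a=O_\varepsilon(q^{-\varepsilon/24}).\tag{7}$$

Consider graphs $H$ on $[v]$ without isolated vertices, where $2\le v\le k$. We may assume that $d(H)=v-w$ is finite. Put $u=\max(w,v/6)$. For large $q$ there are at least $q^v/2$ tuples of distinct elements, so Lemmas 8 and 9 give
$$|\tau(H)|\le2v^{3v}q^{-u/2}.$$
By Theorem 5 with $\eta=\varepsilon/48$, the number of these graphs with a given $w$ is
$$O_\varepsilon\big(2^{vw/2+\eta v^2}\big)=O_\varepsilon\big(q^{(a-\varepsilon)u/2+\varepsilon v/24}\big).$$
The implied constant absorbs the bounded values of $v$. Since $u\ge v/6$, these graphs contribute $O_\varepsilon(v^{6v}q^{-\varepsilon v/24})$ to the sum of $|\tau(H)|^a$.

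Sum over $w$ and over the $\binom kv$ possible sets of nonisolated vertices. The left side of (7) is then
$$O_\varepsilon\Big(\sum_{v\ge2}\big(k^8q^{-\varepsilon/24}\big)^v\Big),$$
which proves (7).

Finally, expanding the indicator of the event $G(x)=G$ gives
$$2^{\binom k2}\nu_k(G)-1=\sum_{H\ne\varnothing}(-1)^{|H\setminus G|}\tau(H).$$
Part (a) follows from (7) with $a=1$. For part (b), Cauchy–Schwarz and Parseval give
$$\Big(\sum_G\big|\nu_k(G)-2^{-\binom k2}\big|\Big)^2\le\sum_{H\ne\varnothing}\tau(H)^2,$$
and (7) with $a=2$ completes the proof. $\square$

## 5. Proof of Theorem 2

The upper bound holds because $\mathcal S_q$ has at most $q$ translates. For the lower bound, put
$$k=\lfloor\log_2q-\log_2\log_2q\rfloor-400,\qquad m=\lfloor k/100\rfloor ,$$
so that $k2^k\le2^{-400}q$. Choose $y_1,\dots,y_k\in\mathbb F_q$ independently and uniformly. They are distinct with probability $1-o(1)$.

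Fix a sign pattern $\sigma\in\{\pm1\}^k$, and write
$$g(x)=\prod_{i=1}^k\big(1+\sigma_i\chi(y_i-x)\big)=\sum_{I\subseteq[k]}g_I(x),\qquad g_I(x)=\prod_{i\in I}\sigma_i\chi(y_i-x).$$
Put $R=\sum_x\sum_{|I|>k/10}g_I(x)$.

Suppose the $y_i$ are distinct. By Weil's bound, the terms with $0<|I|\le k/10$ contribute at most $2^{0.47k}k\sqrt q\le q/4$ in absolute value to $\sum_xg(x)$. If also $|R|\le q/4$, then $\sum_xg(x)\ge q/2>k2^k$. Some $x\notin\{y_1,\dots,y_k\}$ then has $g(x)>0$, and this $x$ realizes the pattern $\sigma$. By the union bound over $\sigma$, it suffices to prove that
$$\mathbb P(|R|>q/4)=o(2^{-k}).$$

For $x\in\mathbb F_q^{2m}$ and $T\subseteq[2m]$, put
$$\theta_x(T)=\Big|\mathbb E_y\,\chi\Big(\prod_{j\in T}(y-x_j)\Big)\Big|.$$
By Weil's bound, $\theta_x(T)\le2m/\sqrt q$ unless every value occurs an even number of times in $(x_j)_{j\in T}$. Independence of the $y_i$ gives
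$$\mathbb ER^{2m}\le\sum_{x\in\mathbb F_q^{2m}}\ \sum_{|I_1|,\dots,|I_{2m}|>k/10}\ \prod_{i=1}^k\theta_x(\{j:i\in I_j\}).$$

First consider tuples $x$ in which some value $x_j$ occurs exactly once. Every $i\in I_j$ then gives a factor at most $2m/\sqrt q$. These tuples contribute at most
$$q^{2m}\,2^{2mk}(2m/\sqrt q)^{k/10}\le q^{2m-k/40}.$$

Every other tuple has $b\le m$ distinct values. For such a tuple, exactly $2^{2m-b}$ sets $T$ contain each value an even number of times. Dropping the size restrictions on the $I_j$, the inner sum is at most
$$\Big(\sum_T\theta_x(T)\Big)^k\le\big(2^{2m-b}+2^{2m}\cdot2m/\sqrt q\big)^k\le2\cdot2^{(2m-b)k},$$
where we used $2^b\le q^{1/100}$. There are at most $\binom qbb^{2m}\le(eq)^bm^{2m-b}$ tuples with $b$ distinct values. Their total contribution is at most
$$2\sum_{b=1}^m(eq)^b(m2^k)^{2m-b}\le2m\,(eqm2^k)^m .$$

Markov's inequality now gives
$$\mathbb P(|R|>q/4)\le16^mq^{-k/40}+2m\Big(\frac{16em2^k}{q}\Big)^m\le16^mq^{-k/40}+2m\,2^{-400m}=o(2^{-k}).$$
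Thus almost every $k$-element subset of $\mathbb F_q$ is shattered. $\square$

## References

1. A. Basak, S. Bhamidi, S. Chakraborty and A. Nobel, *Large subgraphs in pseudo-random graphs*, arXiv:1610.03762.
2. B. Bollobás and A. Thomason, *Graphs which contain all small graphs*, European J. Combin. 2 (1981), 13–15.
3. I. Byrne, J. Byrne and S. M. Cioabă, *The VC-dimension of strongly regular graphs*, arXiv:2609.10330.
4. P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980), 137–252.
5. G. Elek and B. Szegedy, *A measure-theoretic approach to the theory of dense hypergraphs*, Adv. Math. 231 (2012), 1731–1772.
6. J. Ellenberg and M. Shusterman, *Averages of arithmetic functions over conductors of function fields*, arXiv:2601.01242.
7. J. Ellenberg, A. Venkatesh and C. Westerland, *Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields*, Ann. of Math. 183 (2016), 729–786.
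8. R. L. Graham and J. H. Spencer, *A constructive solution to a tournament problem*, Canad. Math. Bull. 14 (1971), 45–48.
9. S. Kim, C. H. Yip and S. Yoo, *Paley-like quasi-random graphs arising from polynomials*, arXiv:2405.09319.
10. D. Kunisky and X. Yu, *A degree 4 sum-of-squares lower bound for the clique number of the Paley graph*, arXiv:2211.02713.
11. Z. Y. Ma, *Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\mathbb F_q[t]$*, arXiv:2606.26440.
12. B. McDonald, A. Sahay and E. L. Wyman, *The VC-dimension of quadratic residues in finite fields*, arXiv:2210.03789.
13. B. Rodgers and A. Sahay, *The VC-dimension of random subsets of finite groups*, arXiv:2506.14219.
14. A. Thomason, *Pseudo-random graphs*, Ann. Discrete Math. 33 (1987), 307–331.

**Further credit.** Bounding arithmetic sums through the homology of configuration spaces follows [7], [6] and [11]. The stratification in Lemma 4(c) is a version, with pinned points, of the classical Fox–Neuwirth decomposition, and is close to the bar-complex filtration in [11].
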